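# Truncated shifted affine Yangians and non-rectangular $W$-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give generators and relations for the universal enveloping algebra of a $W$-algebra of type $A$, tensored with an explicit Weyl algebra, for every nilpotent element and every non-critical level. This algebra is the completed shifted affine Yangian modulo the condition that its Lax matrix is polynomial. The result is an affine analogue of the theorem of Brundan and Kleshchev.

## 1. Introduction

The operator product expansions of a $W$-algebra $\mathcal W^k(\mathfrak g,f)$ are non-linear, and it is difficult to present its universal enveloping algebra by generators and relations. For finite $W$-algebras of type $A$, Brundan and Kleshchev [BK] solved this problem. Each of them is a shifted Yangian modulo the condition that one Cartan series terminates.

In the affine setting, Ueda [U1] mapped Guay's affine Yangian [Gu] onto the universal enveloping algebra of a rectangular $W$-algebra. Kodera and Ueda [KU] expressed this map through the coproduct and the evaluation map. For a general nilpotent element, Ueda [U2, U3] obtained homomorphisms from unshifted affine Yangians attached to Jordan blocks of equal size. Creutzig, Diaconescu and Ma [CDM] conjectured a relationship between the shifted affine Yangians of [FT] and iterated $W$-algebras. A description by relations is stated as an expectation in [U4], already in the rectangular case. In this article, we determine the relations for an arbitrary nilpotent element.

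Take $n\geq3$ and $\mathbf r=(r_1,\dots,r_n)\in\mathbb Z_{\geq0}^n$, and put $r_{i+n}=r_i$ and $N=r_1+\dots+r_n$. Let $f\in\mathfrak{gl}(N)$ have Jordan blocks of sizes $r_1,\dots,r_n$. Throughout, we assume
$$\kappa=k+N\neq0,\qquad \alpha=\kappa-n\neq0 .$$
The shifted affine Yangian $Y_{\mathbf r}$ has Cartan series $D_i(u)=u^{r_i}+\cdots$ and root series $E_{ij}(u)$, $F_{ji}(u)$ for integers $i<j$. In its completion we form the *Lax matrix*
$$T_{ij}(u)=\sum_{c\leq\min(i,j)}F_{ic}(u)D_c(u)E_{cj}(u).$$
Let $Y^{\mathbf r}$ be the quotient by the closed ideal generated by the coefficients of the negative powers of $u$ in all $T_{ij}(u)$. Let $\mathcal A_{\mathbf r}$ be the Weyl algebra with $\max(r_j-r_i,0)$ canonical pairs, of the same weights as $F_{ij}$ and $E_{ji}$, for each $1\leq j\leq n$ and $i>j$.

**Theorem 1.1.** *There is an isomorphism of graded topological algebras*
$$Y^{\mathbf r}\;\cong\;\mathcal U(\mathcal W^k(\mathfrak{gl}(N),f))\,\widehat\otimes\,\mathcal A_{\mathbf r}.$$

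Since zeros may be appended to $\mathbf r$, the theorem covers every $f$ and every $k\neq-N$. We also obtain a PBW basis of $Y^{\mathbf r}$. All completions are taken with respect to the principal grading, which suits highest weight modules, whereas [U2] uses the loop grading. We do not obtain a closed formula for the isomorphism, and we do not treat the critical level.

For the proof, we start from a rectangular $W$-algebra and send some of its highest weights to infinity. We describe what remains once by Yangian currents and once by free fields, and compare the two descriptions.

Several ideas come from earlier work. Completing at a point and returning by a $\mathbb C^\times$-action follows Losev [L] and Bezrukavnikov–Etingof [BE]. Truncation by infinite sums of the form $FDE$ follows Neguţ's proposal for deformed $W$-algebras [N]. Polynomial Lax matrices for finite shifted Yangians appear in [FPT], and infinite Lax matrices of modes appear in [NS].

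In the approach of [CDM] to the generalized AGT conjecture, one must decide whether a module over a shifted affine Yangian comes from a $W$-algebra. Corollary 6.6 gives a necessary and sufficient condition.

## 2. Shifted affine Yangians

We write $i\equiv j$ for congruence modulo $n$. Let $\mathsf Q$ be the affine root lattice, generated by symbols $[i,j]=[i+n,j+n]$ with $[i,j]+[j,h]=[i,h]$. The *height* of $[i,j]$ is $j-i$.

For a $\mathsf Q$-graded algebra $U$, let $J_p$ be the left ideal generated by the elements of height at least $p$. The *completion* of $U$ is $\bigoplus_\gamma\varprojlim_p U_\gamma/(J_p)_\gamma$. In a completed algebra, $J_p$ denotes the closed ideal.

For a series $X(u)$ and a polynomial $g(x)$, put $X[g]=\operatorname{Res}g(u)X(u)$, the coefficient of $u^{-1}$.

**Definition 2.1.** The algebra $Y_{\mathbf r}$ is generated by the coefficients of
$$D_i(u)=u^{r_i}\Big(1+\sum_{s\ge1}D_i^{(s)}u^{-s}\Big),\quad E_i(u)=\sum_{s\geq1}E_i^{(s)}u^{-s},\quad F_i(u)=\sum_{s\geq1}F_i^{(s)}u^{-s}\qquad(i\in\mathbb Z),$$
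of weights $0$, $[i,i+1]$ and $[i+1,i]$. We impose $X_{i+n}(u)=X_i(u-\alpha)$ for $X=D,E,F$, and, for $i\leq j<i+n$,
$$[D_i(u),D_j(v)]=0,\tag{2.1}$$
$$[E_i[g],F_j[g']]=-\delta_{ij}H_i[gg'],\qquad H_i(u)=D_{i+1}(u)D_i(u)^{-1},\tag{2.2}$$
$$D_j(u)^{-1}E_i[g]D_j(u)=E_i\Big[\Big(1-\frac{\delta_{ij}-\delta_{i+1,j}}{u-x}\Big)g\Big].\tag{2.3}$$
For all $i,j$ we impose
$$[E_i^{(s)},E_i^{(t+1)}]-[E_i^{(s+1)},E_i^{(t)}]=E_i^{(s)}E_i^{(t)}+E_i^{(t)}E_i^{(s)},\tag{2.4}$$
$$[E_i^{(s)},E_{i+1}^{(t+1)}]-[E_i^{(s+1)},E_{i+1}^{(t)}]=-E_i^{(s)}E_{i+1}^{(t)},\tag{2.5}$$
$$[E_i^{(s)},E_j^{(t)}]=0\ \ (j\not\equiv i,i\pm1),\qquad [E_i^{(s)},[E_i^{(s')},E_{i\pm1}^{(t)}]]+(s\leftrightarrow s')=0.\tag{2.6}$$
Finally, we impose the images of (2.3)–(2.6) under the anti-involution $\tau$ which fixes $D_i$ and exchanges $E_i$ and $F_i$.

This is the periodic form of the presentation in [BK]. Let $Y^+$ be the algebra generated by the periodic series $E_i(u)$ with relations (2.4)–(2.6), and let $Y^-$ be its counterpart for the $F_i(u)$. By (2.1)–(2.3), $Y_{\mathbf r}=Y^-Y^0Y^+$, where $Y^0$ is generated by the $D_i^{(s)}$.

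We define $E_{ij}(u)\in u^{-1}Y^+[[u^{-1}]]$ for $i<j$ by induction on $j-i$. Put $E_{i,i+1}=E_i$ and
$$G_{ij}(u)=[E_{ij}(u),E_j^{(1)}]+\delta_{i\equiv j}E_i(u)E_{ij}(u)-\delta_{i\equiv j+1}E_{i-1}(u)E_{ij}(u).$$
If $i\not\equiv j+1$, put $E_{i,j+1}=G_{ij}$. Otherwise, require that
$$E_{i,j+1}(u)-E_{i,j+1}(u+\alpha)=\sum_{c=0}^{n-1}G_{i-c,j-c}(u)\tag{2.7}$$
hold for the coefficients of $u^{-2},u^{-3},\dots$. This determines $E_{i,j+1}$ because $\alpha\ne0$. Put $F_{ji}=\tau(E_{ij})$ and $E_{ii}=F_{ii}=1$. This completes the definition of $T(u)$ and $Y^{\mathbf r}$.

**Theorem 2.2.** *The root series satisfy $X_{i+n,j+n}(u)=X_{ij}(u-\alpha)$. The algebra $Y^-$ has a filtration, which we call the order, in which $F_{ij}^{(s)}$ has order $s-1$. For any total ordering of the $F_{ij}^{(s)}$ with $1\le j\le n$, $i>j$ and $s\geq1$, the ordered monomials of order at most $t$ form a basis of the $t$-th filtered piece.*

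The proof is given in Appendix B.

Call $F_{ij}^{(s)}$ *low* if $s\leq r_j$. Let $(F^{\mathbf m})$ be the ordered monomials in the low generators, and put $E^{\mathbf m}=\tau(F^{\mathbf m})$. Their character is
$$\chi_{\mathbf r}=\prod_{1\le j\le n,\ i>j}(1-e^{[i,j]})^{-r_j}.$$
Let $S^{\mathbf r}$ be the polynomial ring in the $D_i^{(s)}$ with $1\le i\le n$ and $s\leq r_i$.

**Lemma 2.3.** *In $Y^{\mathbf r}$, the quotient $J_p/J_{p+1}$ is spanned by the products $F^{\mathbf m}sE^{\mathbf m'}$ with $s\in S^{\mathbf r}$ and $E^{\mathbf m'}$ of height $p$.*

*Proof.* Let $v$ be the class of $1$ in $Y^{\mathbf r}/J_1$. For $i\geq j$, the series $F_{ij}(u)D_j(u)v=T_{ij}(u)v$ is a polynomial. Hence $Y^0v=S^{\mathbf r}v$. Moreover, for $s>r_j$, the vector $F_{ij}^{(s)}v$ lies in $\sum_{s'<s}F_{ij}^{(s')}S^{\mathbf r}v$.

Order the generators so that the low ones come first. By Theorem 2.2 and induction on the order, the vectors $F^{\mathbf m}sv$ span $Y^{\mathbf r}/J_1$. Applying $\tau$, we see that the $sE^{\mathbf m'}$ span the elements of height $p$ modulo $J_{p+1}$. The claim follows because $J_1y\subset J_{p+1}$ for $y$ of height $p$. ∎

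## 3. The Lax matrix of a rectangular $W$-algebra

Consider $\widehat{\mathfrak{gl}}(n)$ with the bracket
$$[e_{ab}t^m,e_{cd}t^{m'}]=(\delta_{bc}e_{ad}-\delta_{ad}e_{cb})t^{m+m'}+m\delta_{m+m',0}(\alpha\delta_{bc}\delta_{ad}+\delta_{ab}\delta_{cd}).$$
Define a $\mathbb Z\times\mathbb Z$ matrix $\mathsf e$ by
$$\mathsf e_{a+pn,b+qn}=e_{ab}t^{q-p}-p\alpha\delta_{ab}\delta_{pq}\qquad(1\le a,b\le n),$$
and give $\mathsf e_{ij}$ the weight $[i,j]$. Let $\epsilon_{ij}$ be the matrix with $1$ in the positions $(i+pn,j+pn)$ and $0$ elsewhere. Taking commutators entry by entry, we have
$$[\mathsf e_{ij},\mathsf e]=\epsilon_{ji}\mathsf e-\mathsf e\,\epsilon_{ji}\qquad(i\not\equiv j\text{ or }i=j).\tag{3.1}$$
For $l$ commuting copies $\mathsf e^{(a)}$ and central variables $z_a$, put
$$T^\square(u)=(u-z_1+\mathsf e^{(1)})\cdots(u-z_l+\mathsf e^{(l)}).$$
Solving order by order in $u^{-1}$ gives a unique Gauss decomposition $T^\square=FDE$ over the completed enveloping algebra. In this section, $D_i,E_{ij},F_{ij}$ denote its entries, with $E_i=E_{i,i+1}$ and $F_i=F_{i+1,i}$.

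**Lemma 3.1.** *Fix $h\in\mathbb Z$, and put*
$$\mathsf p=\epsilon_{hh},\qquad \nu=\operatorname{diag}(\lfloor (i-h)/n\rfloor)_{i},\qquad \Lambda=\mathsf p\,(u-\alpha\nu+\tfrac12)-\nu.$$
*Let $\mathsf e_+$ and $\mathsf e_-$ be the strictly upper and strictly lower triangular parts of $\sum_a\mathsf e^{(a)}$. Put $A_+=[\mathsf p,\mathsf e_+]$ and $A_-=[\mathsf e_-,\mathsf p]$. There is an element $\Theta_h$ such that*
$$[\Theta_h,T^\square]=(A_-+\Lambda)T^\square-T^\square(A_++\Lambda).$$

The proof is given in Appendix A.

**Theorem 3.2.** *The entries of $F,D,E$ satisfy the periodicity conditions, the relations (2.2)–(2.6) and their images under $\tau$, and the recursions defining the root series. Relation (2.1) holds on any module spanned by $Y^-v$, where $v$ is a common eigenvector of the $D_i(u)$.*

*Proof.* Periodicity is inherited from $\mathsf e$. The anti-involution $\mathsf e^{(a)}_{ij}\mapsto\mathsf e^{(l+1-a)}_{ji}$, $z_a\mapsto z_{l+1-a}$ plays the role of $\tau$.

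Multiply the identity of Lemma 3.1 by $F^{-1}$ on the left and $E^{-1}$ on the right, and separate the triangular parts. This gives
$$[\Theta_h,D]=0,\qquad[\Theta_h,E]=\Lambda E-E(A_++\Lambda),\qquad[\Theta_h,F]=(A_-+\Lambda)F-F\Lambda .$$
Thus $\operatorname{ad}\Theta_h$ sends $E_i[g]$ to $E_i[\ell g]$ and $F_i[g]$ to $-F_i[\ell g]$. Here $\ell$ is a polynomial of degree at most one, and $\ell=x+\frac12$ for $i=h$.

By (3.1), $[E_h^{(1)},T^\square]=\epsilon_{h+1,h}T^\square-T^\square\epsilon_{h+1,h}$. The same separation gives
$$[E_h^{(1)},F_i]=\delta_{i\equiv h}(1-H_i),\qquad [E_h^{(1)},D_i]=D_i(\delta_{i\equiv h+1}E_{i-1}-\delta_{i\equiv h}E_i),$$
$$[E_h^{(1)},E_{ij}]=-\delta_{j\equiv h}E_{i,j+1}+\delta_{i\equiv h+1}(E_{i-1,j}-E_{i-1}E_{ij})+\delta_{i\equiv h}E_iE_{ij}.\tag{3.2}$$
For $h=j$, (3.2) reads $E_{i,j+1}-\delta_{i\equiv j+1}E_{i-1,j}=G_{ij}$. This yields the recursions.

These formulas also give (2.2) and (2.3) for $g=1$, and the first relation of (2.6) for $s=1$. Applying $\operatorname{ad}\Theta_i$ repeatedly proves these three relations in general.

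The relations (2.4), (2.5) and the Serre relations hold when all of $s,s',t$ equal $1$, by (3.2) and the Serre relations of $\widehat{\mathfrak{sl}}(n)$. Regard such a relation as a linear function of a test polynomial with one variable for each current, symmetric in variables with the same index. Its indices lie in some $\{i,i+1\}$. Conjugation by $D_i(u)$ multiplies the test polynomial by $\prod(1-\frac1{u-x})$, over the variables of index $i$. Conjugation by $D_{i+2}(u)$ multiplies it by $\prod(1+\frac1{u-x})$, over those of index $i+1$. The coefficients of these products generate all test polynomials, so the relations hold in general.

Finally, the conjugations by the $D_j(u)$ commute with each other on $Y^-$ by (2.3). This proves the last assertion. ∎

By [AM] (see [KU, Section 4] for this normalization), the rectangular $W$-algebra of type $(l^n)$ is freely generated by the matrix entries of the coefficients $W^{(s)}$ of
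$$(-\alpha\partial_z+e^{(1)}(z))\cdots(-\alpha\partial_z+e^{(l)}(z)).$$
This is the formal adjoint of the operator in [AM], with the factors renumbered.

Except in the appendices, we now set $z_a=(a-l)\alpha$. Then $T^\square(u)$ is the matrix of $z^l$ times this operator on $\mathbb C^n\otimes z^{-u/\alpha}\mathbb C[z^{\pm1}]$. Hence the coefficient of $u^{l-s}$ in $T^\square_{ij}(u)$ is the corresponding mode of $W^{(s)}$, plus a linear combination of $1$ and modes of the $W^{(s')}$ with $s'<s$.

## 4. $W$-algebras of type $A$

We keep $\kappa$ fixed and write $\mathcal W_{\mathbf r}=\mathcal W^{\kappa-N}(\mathfrak{gl}(N),f)$. As in [U2], the inner product is $k\operatorname{tr}(xy)+\operatorname{tr}x\operatorname{tr}y$.

A *pyramid* $\pi$ is a family of intervals $I_1,\dots,I_n\subset\mathbb Z$, called rows, with $|I_i|=r_i$, totally ordered by inclusion. Let $V_a$ have the basis $\{v_{a,i}\mid a\in I_i\}$. Then $f=\sum_a f_a$, where $f_a\colon V_a\to V_{a+1}$ sends $v_{a,i}$ to $v_{a+1,i}$, or to $0$ at the end of a row. We use three known results.

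1. **Generators** [KW]. The algebra $\mathcal W_{\mathbf r}$ is graded by conformal weight and by weights of the torus $(\mathbb C^\times)^n$ which rescales the rows. It is freely generated, with $\min(r_a,r_b)$ generators of weight $\varepsilon_a-\varepsilon_b$ for each pair $(a,b)$. Its associated Poisson variety is the Slodowy slice $\mathcal S_{\mathbf r}$.

2. **Change of pyramid** [BG, AKM]; see also [GJ]. Different pyramids give isomorphic vertex algebras, compatibly with the torus and with the identification of the associated variety with $\mathcal S_{\mathbf r}$. The conformal weight changes by an integral linear function of the torus weight. We allow all such shifts of the conformal weight.

3. **Screening operators** [G1, Theorem A]. The Miura map embeds $\mathcal W_{\mathbf r}$ in the tensor product of the affine vertex algebras of the $\mathfrak{gl}(V_a)$, each of shifted level $\kappa$. For generic $\kappa$, its image is the set of $w$ such that
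$$\operatorname{Res}_z e^{zL_{-1}}Y(w,-z)f_a=0\quad\text{for all }a.\tag{4.1}$$
Here $f_a$ is regarded as a vector of the Weyl module induced from $\operatorname{Hom}(V_a,V_{a+1})$, and $L_{-1}$ is the Sugawara operator.

A torus fixed point $X\in\mathcal S_{\mathbf r}$ is block diagonal. The coefficients of the polynomials $\det(u+X_i)$ of its blocks are coordinates on the fixed locus.

Let $\mathcal H$ be the Heisenberg vertex algebra of level $\kappa$. The next theorem removes one box from $\mathbf r$. Its proof follows the method of [G2].

**Theorem 4.1.** *Suppose $r_i>0$, and let $\mathbf r'$ be obtained by lowering $r_i$ by one. Let $c$ be the number of $j\in\{1,\dots,n\}\setminus\{i\}$ with $r_j\geq r_i$. There is a graded homomorphism*
$$\mathcal W_{\mathbf r}\to\mathcal W_{\mathbf r'}\otimes\mathcal H\otimes(\beta\gamma)^{\otimes c}$$
*whose associated map $\theta\colon\mathcal S_{\mathbf r'}\times\mathbb C\times T^*\mathbb C^c\to\mathcal S_{\mathbf r}$ has the following properties.*

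1. *At a fixed point $(X',b,0)$, it multiplies the $i$-th polynomial by $u+b$ and leaves the others unchanged.*
2. *It is étale wherever $\det(X'-b)\neq0$.*

*Proof.* Choose the pyramid in which the rows of length at least $r_i$ start in column $1$ and the other rows start in column $2$. Removing $v_{1,i}$ leaves a pyramid for $\mathbf r'$.

Write $V_1=V'\oplus\mathbb Cv_{1,i}$, where $V'$ is spanned by the other $v_{1,j}$. For each of these $j$, the element $x_j=\sum_{a\in I_i}e^{(a)}_{ij}$ commutes with $f$. Hence so does $g_\gamma=1+\sum_j\gamma_jx_j$.

Apply to the first column the generalized Wakimoto homomorphism $\omega$ attached to the cell of hyperplanes $g_\gamma V'\subset V_1$ [F, Section 6.3]. Its target is the affine vertex algebra of $\mathfrak{gl}(V')$ tensored with $\mathcal H\otimes(\beta\gamma)^{\otimes c}$. It preserves the conformal vector up to the derivative of a current, so it preserves $L_{-1}$.

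The $\mathfrak{gl}(V_1)$-module $\mathbb C[\gamma]\otimes V'^*$ consists of the sections over the cell of the dual of the tautological bundle. Therefore $\xi\mapsto\xi g_\gamma|_{V'}$ is a module map from $V_1^*$, and it extends to the Weyl modules. The induced map sends $f_1$ to
$$f_1g_\gamma|_{V'}=g_\gamma f_1',\qquad f_1'=f_1|_{V'}.$$

Put $\Gamma=\exp\sum_j(\gamma_j\bar x_j)_{(0)}$, where $\bar x_j$ is the part of $x_j$ in the columns $a\geq2$. The exponent preserves conformal weight and raises the eigenvalue of $\sum_{a\geq2}e_{ii}^{(a)}$, so it is locally nilpotent. Thus $\Gamma$ is an automorphism of the vertex algebra and acts compatibly on the Weyl modules. It commutes with $L_{-1}$, sends $f_1'$ to $g_\gamma f_1'$, and fixes $f_a$ for $a\geq2$.

By (4.1), $\Gamma^{-1}\omega$ maps $\mathcal W_{\mathbf r}$ into $\mathcal W_{\mathbf r'}\otimes\mathcal H\otimes(\beta\gamma)^{\otimes c}$ for generic $\kappa$. The Miura maps are injective at every level, and their images form algebraic families of constant graded dimension. So the inclusion holds for all $\kappa$.

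Classically, $\omega$ conjugates a block triangular matrix and $\Gamma$ conjugates each column. This gives the first property, and it also gives $\det(u+\theta)=\det(u+X')(u+b)$.

For the second property, let $c_1,\dots,c_N$ be the coefficients of the characteristic polynomial on $\mathcal S_{\mathbf r}$. Compare the top non-zero exterior power of the Poisson tensor with the contraction of $dc_1\wedge\dots\wedge dc_N$ and the inverse volume form. They are proportional, and both vanish exactly at the non-regular elements, which have codimension at least two. So their ratio is a non-zero constant.

The same holds on the source of $\theta$, with the functions $c_1',\dots,c'_{N-1},b$. The map $\theta$ is a Poisson map between spaces of equal dimension. Its Jacobian is therefore a non-zero multiple of $\partial(c_1,\dots,c_N)/\partial(c_1',\dots,c_{N-1}',b)=\pm\det(X'-b)$. ∎

Suppose that $\mathbf r\leq\mathbf s$ componentwise. Iterating Theorem 4.1, and changing the pyramid between the steps, we obtain a graded homomorphism
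$$\mathcal W_{\mathbf s}\to\mathcal W_{\mathbf r}\otimes\mathcal O.\tag{4.2}$$
Here $\mathcal O$ is a tensor product of $\beta\gamma$-systems and one copy of $\mathcal H$ for each removed box. Choose distinct non-zero numbers $b_t$, one for each removed box. The associated map of (4.2) is étale at $(0,b,0)$.

For $\mathbf s=(l^n)$, the slice $\mathcal S_{\mathbf s}$ is the space of monic matrix polynomials $\mathsf t(u)$ of degree $l$. The point $(0,b,0)$ goes to $\operatorname{diag}(u^{r_i}\bar Q_i(u))$, where $\bar Q_i(u)=\prod(u+b_t)$ over the boxes removed from row $i$.

**Lemma 4.2.** *At this point, the differentials of the coordinates of $\mathcal S_{\mathbf r}$ span the annihilator of the space of tangent vectors whose $(a,b)$-entry is divisible by $u^{\min(r_a,r_b)}$ for all $a,b$.*

*Proof.* For diagonal entries, this follows from the description of the map on fixed points. In non-zero weights, the common kernel of the differentials consists of the $\beta\gamma$-directions, which lie in the image of the Poisson tensor. The bracket is
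$$\{\mathsf t_{ab}(u),\mathsf t_{cd}(v)\}=\frac{\mathsf t_{cb}(u)\mathsf t_{ad}(v)-\mathsf t_{cb}(v)\mathsf t_{ad}(u)}{u-v}.$$
So, at our point, every vector in this image has the stated divisibility. In the $(a,b)$-entry, both spaces have codimension $\min(r_a,r_b)$. ∎

## 5. The universal enveloping algebra of $\mathcal W^k(\mathfrak{gl}(N),f)$

### 5.1. Algebras acting on Verma modules

A *pair* $(M,A)$ over a commutative ring $B$ consists of a $\mathsf Q$-graded $B$-module $M$ and a graded $\mathbb C$-algebra $A$ of $B$-linear operators on it. The *depth* of a vector is minus its height. We require that the weight spaces be free, that each depth have finite rank, that no negative depth occur, and that the part of depth zero be $Bv$. Let $v^*$ be the coefficient of $v$.

We call $A$ *complete* if it contains every homogeneous operator which, for each $p$, agrees in depth at most $p$ with an element of $A$.

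**Definition 5.1.** The pair $(M,A)$ is *triangular* if the following hold.

* $A$ is complete and $Av=M$.
* Every $a\in A$ which vanishes in depth less than $p$ agrees in depth $p$ with a finite sum of operators $m\otimes\lambda$, where $m\in M$ and $\lambda\in v^*A$.

**Lemma 5.2.** *Let $U$ be a completed algebra such that $S=U_0/(J_1)_0$ is a commutative domain, and put $M=U/J_1$. Let $(y_c^-)$ and $(y_c^+)$ be families of opposite weights, finite in each height, consisting of $1$ and elements of negative, respectively positive, height. Suppose that:*

* *the products $y_c^-sy_{c'}^+$, with $s\in S$ and $y_{c'}^+$ of height $p$, span $J_p/J_{p+1}$;*
* *in each weight, $\det(v^*y_{c'}^+y_c^-v)\neq0$.*

*Then the $y_c^-v$ form an $S$-basis of $M$, the coefficients $s$ in such expressions are unique, $U$ acts faithfully, and $(M,U)$ is triangular.*

*Proof.* By the second assumption, the $y^-_cv$ are independent over $S$, and so are the $v^*y^+_c$. An element of $J_p$ with leading part $\sum y_c^-s_{cc'}y_{c'}^+$ vanishes in depth less than $p$. In depth $p$ it equals $\sum s_{cc'}\,y_c^-v\otimes v^*y_{c'}^+$, which vanishes only if all $s_{cc'}=0$. Hence $J_p$ is exactly the annihilator of the part of depth less than $p$. All the assertions follow. ∎

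**Lemma 5.3.** *Let $(M,A)$ be triangular.*

1. *If $A'\subset A$ is a complete graded subalgebra with $A'v=M$ and $v^*A'=v^*A$, then $A'=A$.*
2. *If $\mathcal G$ is a graded right ideal with $\mathcal GM=M$, then for every $p$ some element of $\mathcal G$ is the identity in depth at most $p$.*

*Proof.* Suppose that $a\in A$ vanishes in depth less than $p$, and write it in depth $p$ as $\sum a_jv\otimes v^*a_j'$, with $a_j'$ of height $p$. Then $a-\sum a_ja_j'$ vanishes in depth at most $p$. In case (1) we can take $a_j,a_j'\in A'$. In case (2) we can take $a_j\in\mathcal G$, because $M=\mathcal GAv=\mathcal Gv$. Both claims follow by induction on $p$. ∎

Now let $(M,A)$ be a triangular pair over $S=\mathbb C[s_1,\dots,s_N]$. Assign positive degrees to the $s_c$, and integer degrees to a homogeneous basis of $M$. Put
$$R=\mathbb C[[\hbar,\hbar^{\deg s_1}s_1,\dots,\hbar^{\deg s_N}s_N]],\qquad K=R[\hbar^{-1}]\subset S((\hbar)),\qquad\mathbb M=K\otimes_SM.$$
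Let $\mathfrak m$ be the maximal ideal of $R$. Let $\mathbf M\subset\mathbb M$ be the $R$-lattice spanned by the vectors $\hbar^{\deg m}m$, for $m$ in the basis. We assume:

$(*)$ Each $s_c$ has a lift $\tilde s_c\in A$ such that $\hbar^{\deg s_c}\tilde s_c$ preserves $\mathbf M$.

A sequence of operators on $\mathbb M$ *converges* if, on each weight space, it converges $\mathfrak m$-adically after multiplication by a fixed power of $\hbar$.

Every $K$-linear operator has an expansion $\sum_j\hbar^ja_j$ with operators $a_j$ on $M$. Let $\overline A$ be spanned by the homogeneous operators with all $a_j\in A$. It is the smallest complete algebra that is closed under limits and contains $A$ and $\hbar^{\pm1}$.

The pair $(\mathbb M,\overline A)$ is triangular over $K$, and
$$v^*\overline A=K\,v^*A.\tag{5.1}$$
Indeed, by $(*)$, ordered power series in $\hbar$ and the $\hbar^{\deg s_c}\tilde s_c$ converge, so $\overline A$ acts on $v$ by all scalars in $K$. It remains to use the following fact. If $X$ is a submodule of a finite free $S$-module $X'$, then a vector of $K\otimes X'$ with all its coefficients in $X$ lies in $K\otimes X$. This holds because the Rees module of $X$ is finitely generated.

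**Lemma 5.4.** *Let $(M,A)$ and $(M',A')$ be two such pairs. Suppose that an isomorphism $R\cong R'$ fixing $\hbar$ and a compatible graded isomorphism $\mathbf M\cong\mathbf M'$ carry $\overline A$ onto $\overline{A'}$. Then $(M,A)\cong(M',A')$.*

*Proof.* Identify the completed objects. Let $\mathbf G$ be the group of pairs consisting of an automorphism of $R$ that rescales $\hbar$ and a compatible graded automorphism of $\mathbf M$ that normalizes $\overline A$.

For each $p$ and each weight, consider the lattice-preserving operators in depth at most $p$ whose coefficients are restrictions of elements of $A$. They form the $\mathfrak m$-adic closure of the lattice-preserving restrictions of $\overline A$. Normalizing $\overline A$ means stabilizing all these closed subspaces. Hence $\mathbf G$ is a countable inverse limit of linear algebraic groups.

The substitution $\hbar\mapsto t\hbar$ in the two expansions gives two homomorphisms $\mathbb C^\times\to\mathbf G$. Maximal pro-tori of $\mathbf G$ are conjugate. Indeed, we may take the transition maps to be surjective, and then conjugating elements lift step by step. So, after conjugating the second homomorphism, we may assume that the two actions commute. Correcting by the first action, we may also assume that the conjugating element fixes $\hbar$.

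Both actions have finite-dimensional eigenspaces on $R$, on the weight spaces of $\mathbf M$, and on the $R$-linear maps between weight spaces. Since they commute, they have the same locally finite vectors. Setting $\hbar=1$ in these vectors identifies $S$ with $S'$ and $M$ with $M'$.

The restriction of $a\in A$ to bounded depth is locally finite for the first action, and hence for the second. It is therefore the restriction of a finite sum $\sum\hbar^ja_j'$ with $a_j'\in A'$. Setting $\hbar=1$ and using completeness gives $A\subset A'$. The opposite inclusion follows by symmetry. ∎

### 5.2. Verma modules of $W$-algebras

For $w\in\mathcal W_{\mathbf r}$ of conformal weight $\Delta$, write $w(z)=\sum w_mz^{-m-\Delta}$. If $w$ has torus weight $\varepsilon_a-\varepsilon_b$, give $w_m$ the weight $[a,b+mn]$. This extends to a $\mathsf Q$-grading of all modes.

We define $\mathcal U(\mathcal W_{\mathbf r})$ as in [MNT, U2], using the completion of Section 2. A shift of the conformal weight changes this graded algebra only by the spectral flow automorphism of a torus current.

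Give $w_m$ the degree $\Delta$. By the Borcherds identities, commutators lower the degree. Modulo lower degree, the modes of a field are the Fourier coefficients of the corresponding function on $\mathcal S_{\mathbf r}$, evaluated on the series $\sum w_mz^{-m}$ of the generators.

Degrees are bounded below in each weight, since they differ from the positive Dynkin degrees by a function of the weight. So we can reorder monomials in the modes of the generators by induction on the degree. We place first the *creation modes* (negative height), then the $N$ modes of height zero, and then the *annihilation modes* (positive height).

**Theorem 5.5.** *The weight zero part $S_{\mathbf r}$ of $M_{\mathbf r}=\mathcal U(\mathcal W_{\mathbf r})/J_1$ is the polynomial ring in the $N$ modes of height zero. The ordered monomials in the creation modes and in the annihilation modes satisfy the assumptions of Lemma 5.2.*

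We first make a construction for any $\mathbf r$ for which the theorem holds, such as $\mathbf r=0$. Consider (4.2). Since $\kappa\neq0$, the modes of non-zero height of the generators of $\mathcal O$ generate a Weyl algebra $\mathcal A$. Let $\mathcal F$ be its Fock module.

Apply Section 5.1 to $(M_{\mathbf r}\otimes\mathcal F,\ \mathcal U(\mathcal W_{\mathbf r})\widehat\otimes\mathcal A)$, with the basis of ordered monomials. We obtain $R$, $K$, $\mathbf M\subset\mathbb M$ and a completed algebra, which we call $\mathcal C$.

Let the Heisenberg zero modes act by $b_t/\hbar$. Then $\mathcal W_{\mathbf s}$ acts on $\mathbb M$ by elements of $\mathcal C$. All *scaled modes* $\hbar^\Delta w_m$ preserve $\mathbf M$ and commute modulo $\hbar$.

**Lemma 5.6.** *The ordered monomials in the scaled creation modes of $\mathcal W_{\mathbf s}$, applied to $v$, form an $R$-basis of $\mathbf M$. The functionals $v^*y$, with $y$ an ordered monomial in the annihilation modes of $\mathcal W_{\mathbf s}$, form a $K$-basis of $v^*\mathcal C$.*

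*Proof.* The space $\mathbf M/\mathfrak m\mathbf M$ is the polynomial ring in the scaled creation modes of $\mathcal W_{\mathbf r}\otimes\mathcal O$. The other scaled modes of the generators act on it by zero, except for the Heisenberg zero modes, which act by $b_t$.

So the scaled creation modes of $\mathcal W_{\mathbf s}$ act by homogeneous polynomials. Their linear parts are given by the differential of the associated map at $(0,b,0)$, which is invertible. By induction on the depth, these polynomials generate the polynomial ring freely. Nakayama's lemma gives the first claim. The same argument for the right module generated by $v^*$, together with (5.1), gives the second. ∎

*Proof of Theorem 5.5.* We prove it for $\mathcal W_{\mathbf s}$, using (4.2) with $\mathbf r=0$. The algebra $S_{\mathbf s}$ is spanned by ordered monomials in the modes of height zero, and it maps to the polynomial ring in the Heisenberg zero modes. The leading terms of the images of its generators are algebraically independent by Theorem 4.1(1). So the map is injective, and $S_{\mathbf s}$ is a polynomial ring.

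By Lemma 5.6, the matrices $(v^*y^+y^-v)$ specialize to matrices of the non-degenerate pairing of the Fock module. Hence their determinants are non-zero. ∎

## 6. Shifted affine Yangians and non-rectangular $W$-algebras

Fix $\mathbf r$, choose $l>\max r_i$, and use Section 5.2 with $\mathbf s=(l^n)$. In this section, $D,E,F$ denote the Gauss factors of $T^\square$ acting on $\mathbb M$. Their coefficients lie in $\mathcal C$, and the operators $\hbar^sD_i^{(s)}$, $\hbar^sE_{ij}^{(s)}$, $\hbar^sF_{ij}^{(s)}$ preserve $\mathbf M$.

By Theorem 3.2 and Lemma 5.6, $\mathbb M$ is a $Y_{(l^n)}$-module with
$$\mathbb M=KY^-v,\qquad v^*\mathcal C=Kv^*Y^+.\tag{6.1}$$
It is *non-degenerate*, which means that the functionals in $v^*Y^+$ separate its vectors.

By Hensel's lemma, we can write $D_i(u)v=P_i(u)Q_i(u)v$ with monic polynomials $P_i,Q_i$ such that, in $R[\xi]$,
$$\hbar^{r_i}P_i(\xi/\hbar)\equiv\xi^{r_i},\qquad\hbar^{l-r_i}Q_i(\xi/\hbar)\equiv\bar Q_i(\xi)\pmod{\mathfrak m}.$$
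Modulo $\hbar$, the coefficients of the first polynomials are the coordinates on the fixed locus of $\mathcal S_{\mathbf r}$, by Theorem 4.1(1). Together with $\hbar$, they form a regular system of parameters of $R$.

Thus, sending $D_i^{(s)}$ to the $s$-th coefficient of $P_i$, we identify $R$ also with the ring built from $S^{\mathbf r}$ in Section 5.1, where $\deg D_i^{(s)}=s$.

### 6.1. The action of $Y^{\mathbf r}$

Call a polynomial *near* if it is a product of shifts $P_j(u+c)$ with $c\in\mathbb C$, and *far* if it is a product of shifts $Q_j(u+c)$. Since all $b_t\neq0$, a near and a far polynomial generate the unit ideal of $K[u]$.

On each weight space, $F_i(u)$, $D_i(u)^{\pm1}$ and $E_i(u)$ are rational, with a denominator of the form (near)·(far). For $F_i(u)v$ this holds because $F_i(u)D_i(u)v=T^\square_{i+1,i}(u)v$. For the induction step, the quadratic relations have the form
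$$F_i[(x-c)g]F_j[g']-F_i[g]F_j[xg']=F_j[g']F_i[(x-c')g]-F_j[xg']F_i[g].$$
So, if $G(u)$ is a denominator for $F_i(u)w$ and $F_j(u)w$, then $G(u)G(u-c)$ is one for $F_i(u)F_j[g']w$. The claims for $D_i^{\pm1}$ and $E_i$ then follow from (2.3) and (2.2).

Partial fractions now give $E_i=E_i^0+E_i^\infty$ and $F_i=F_i^0+F_i^\infty$, with near and far denominators respectively.

**Lemma 6.1.** *The module $\mathbb M$ has a grading by non-negative integers in which $v,D_i,E_i^0,F_i^0$ have degree $0$, $F_i^\infty$ has degree $1$, and $E_i^\infty$ has degree $-1$.*

*Proof.* Put $C_i(u)=u^{-nl}\prod_{c=0}^{n-1}D_{i-c}(u+c)$. By (2.3), it commutes with $F_j$ for $j\not\equiv i$, and
$$C_i(u)F_i[g]C_i(u)^{-1}=F_i\Big[\Big(1-\frac{\kappa}{(u-x)(u-x+\kappa-1)}\Big)g\Big].$$
Since $\kappa\neq0$, the coefficient of $u^{-s-2}$ in the logarithm of this factor has degree exactly $s$ in $x$. Hence, for any $\varphi_1,\dots,\varphi_n\in K[x]$, some $K$-linear combination $\mathcal N$ of $1$ and the coefficients of the $\log C_i(u)$ satisfies
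$$[\mathcal N,F_i[g]]=F_i[\varphi_ig],\qquad[\mathcal N,E_i[g]]=-E_i[\varphi_ig],\qquad\mathcal Nv=0.$$
In bounded depth, take $\varphi_i\equiv0$ modulo the near denominator and $\varphi_i\equiv1$ modulo the far one. By (6.1), the eigenspaces of $\mathcal N$ give the grading. ∎

Write $\mathbb M=\mathbb L\oplus\mathbb M^+$, where $\mathbb L$ has degree zero and $\mathbb M^+$ has positive degree. We identify $\mathbb L$ with $\mathbb M/\mathbb M^+$. On $\mathbb L$, put
$$\tilde D_i=D_i/Q_i,\qquad\tilde F_i[g]=F_i^0[g],\qquad\tilde E_i[g]=E_i^0[gQ_i/Q_{i+1}].$$
Here $Q_{i+1}$ is inverted modulo the near denominator.

**Lemma 6.2.** *These operators make $\mathbb L$ a non-degenerate $Y^{\mathbf r}$-module, generated over $K$ by $v$, with $\tilde D_i(u)v=P_i(u)v$.*

*Proof.* All the relations except (2.2) are preserved when the test polynomials of each current are multiplied by a fixed function. By (2.3), the $\tilde D_i^{\pm1}$ have near denominators on $\mathbb L$. So (2.2) on $\mathbb M$ shows that $[\tilde E_i[g],\tilde F_i[g']]$ is minus the sum of the near residues of
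$$gg'(Q_i/Q_{i+1})H_i=gg'\tilde D_{i+1}\tilde D_i^{-1},$$
and these are all its finite residues. Hence $Y_{\mathbf r}$ acts. Generation and non-degeneracy follow from (6.1) and Lemma 6.1.

It remains to prove that the Lax matrix $\tilde T(u)$ of this action is polynomial. The operator $F_{ic}$ preserves $\mathbb M^+$ and induces $\tilde F_{ic}$. The operator $E_{cj}$ preserves $\mathbb L$, where it is obtained from $\tilde E_{cj}$ by replacing each $\tilde E_a[g]$ with $\tilde E_a[gQ_{a+1}/Q_a]$.

Expand scalars in $S^{\mathbf r}((\hbar))$. Then
$$Q_a(u)=q_a(1+O(\hbar)),\qquad q_a=\bar Q_a(0)\hbar^{r_a-l}=q_{a+n}.$$
The expansion of $Q_{a+1}/Q_a$ may be used term by term, since $\hbar x$ is topologically nilpotent modulo a near polynomial. Let $y^\pm\in Y^\pm$ act through the tilde operators. Then
$$v^*y^+T^\square_{ij}(u)y^-v=q_j\big(v^*y^+\tilde T_{ij}(u)y^-v+O(\hbar)\big).$$
The left side is a polynomial in $u$. By (2.1)–(2.3), the coefficients of $v^*y^+\tilde T_{ij}(u)y^-v$ lie in $S^{\mathbf r}$. So this series is also a polynomial, and non-degeneracy completes the proof. ∎

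**Theorem 6.3.** *The vectors $\tilde F^{\mathbf m}v$ form a $K$-basis of $\mathbb L$. Every homogeneous element of $Y^{\mathbf r}$ is uniquely a convergent sum $\sum F^{\mathbf m}s_{\mathbf m\mathbf m'}E^{\mathbf m'}$ with $s_{\mathbf m\mathbf m'}\in S^{\mathbf r}$. The algebra $Y^{\mathbf r}$ acts faithfully on $M^{\mathbf r}=Y^{\mathbf r}/J_1$, this pair is triangular over $S^{\mathbf r}$, and $\mathbb L=K\otimes_{S^{\mathbf r}}M^{\mathbf r}$.*

*Proof.* Since $S^{\mathbf r}$ embeds in $K$, Lemmas 2.3 and 6.2 show that $M^{\mathbf r}_0=S^{\mathbf r}$. They also show that the $\tilde F^{\mathbf m}v$ span $\mathbb L$.

The same holds for $\mathbf r'=(l-r_1,\dots,l-r_n)$. Extend scalars to an algebraic closure of the fraction field of $K$, and let $\mathbb L'$ be the specialization of $M^{\mathbf r'}$ at the highest weight $(Q_i)$. It is non-zero, and $\operatorname{ch}\mathbb L'\leq\chi_{\mathbf r'}$. By the argument at the beginning of this subsection, its currents have far denominators.

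Since the poles on $\mathbb L$ and on $\mathbb L'$ are disjoint, the Drinfeld coproduct (cf. [GTL]) is defined on $\mathbb L\otimes\mathbb L'$:
$$D_i\mapsto D_i\otimes D_i,\qquad E_i\mapsto E_i\otimes1+(H_i\otimes E_i)^\infty,\qquad F_i\mapsto(F_i\otimes H_i)^0+1\otimes F_i.$$
The superscripts denote the far and near polar parts. These operators satisfy (2.1)–(2.3). In (2.2), the mixed terms cancel by (2.3), and the two remaining terms are the near and the far residues of $H_i\otimes H_i$.

The relations (2.1)–(2.3) alone determine the simple module of a given highest weight. Hence $\mathbb M$ is a subquotient of $\mathbb L\otimes\mathbb L'$, and
$$\chi_{\mathbf r}\chi_{\mathbf r'}=\operatorname{ch}\mathbb M\leq\operatorname{ch}\mathbb L\cdot\chi_{\mathbf r'}\leq\chi_{\mathbf r}\chi_{\mathbf r'}.$$
So $\operatorname{ch}\mathbb L=\chi_{\mathbf r}$, and the $\tilde F^{\mathbf m}v$ form a basis.

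By Lemma 2.3, the functionals $v^*\tilde E^{\mathbf m}$ span $v^*Y^+$ over $S^{\mathbf r}$. They therefore separate the vectors of $\mathbb L$, and Lemma 5.2 applies. ∎

### 6.2. Comparison with the $W$-algebra

Let $\mathbf L$ be the image of $\mathbf M$ in $\mathbb L$. Give $F^{(s)}_{ij}$ the degree $s$.

**Lemma 6.4.** *The vectors $\hbar^{\deg F^{\mathbf m}}\tilde F^{\mathbf m}v$ form an $R$-basis of $\mathbf L$. Moreover, some of the canonical pairs of $\mathcal A$ generate a subalgebra $\mathcal A_{\mathbf r}$ with the following property. If $e\in\mathcal C$ is the projection onto the vacuum of the remaining pairs, then the natural map $\phi\colon e\mathbf M\to\mathbf L$ is an isomorphism.*

*Proof.* By the proof of Lemma 5.6, $\mathbf M/\mathfrak m\mathbf M$ is the ring of functions on the space $\mathcal X$ of periodic families $(\mathsf t_{ij}(\xi))_{i>j}$ of polynomials of degree less than $l$. Here $\hbar^lT^\square_{ij}(\xi/\hbar)$ acts as $\mathsf t_{ij}(\xi)$ for $i>j$, as $\xi^{r_j}\bar Q_j(\xi)$ for $i=j$, and as zero for $i<j$. Thus $F_{ij}(\xi/\hbar)$ acts as $\mathsf t_{ij}/(\xi^{r_j}\bar Q_j)$.

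The $F_{ij}$ preserve $\mathbb M^+$, and $\tilde F_{ij}(u)P_j(u)v$ is a polynomial. So $\mathbf L/\mathfrak m\mathbf L$ is a quotient of $\mathbb C[\mathcal X']$, where $\mathcal X'\subset\mathcal X$ is the linear subspace defined by $\bar Q_j\mid\mathsf t_{ij}$. The low generators are coordinates on $\mathcal X'$. Nakayama's lemma and Theorem 6.3 give the first claim, and they show that $\mathbf L/\mathfrak m\mathbf L=\mathbb C[\mathcal X']$.

By Lemma 4.2, the linear parts of the creation modes of $\mathcal W_{\mathbf r}$ are coordinates on the residues of the $\mathsf t_{ij}$ modulo $\xi^{\min(r_i,r_j)}$. Since $\bar Q_j(0)\neq0$, they remain independent on $\mathcal X'$. In each weight, we complete them to a basis of the linear functions on $\mathcal X'$ by linear parts of creation modes of $\mathcal O$. This requires $r_j-\min(r_i,r_j)$ modes for each $(i,j)$.

These modes and their conjugates generate $\mathcal A_{\mathbf r}$. With this choice, $\phi$ is an isomorphism modulo $\mathfrak m$, and hence an isomorphism. ∎

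**Lemma 6.5.** *The map $\phi$ carries $e\,\mathcal Ce$ onto $\overline{Y^{\mathbf r}}$.*

*Proof.* The operators $\hbar^s\tilde D_i^{(s)}$ preserve $\mathbf L$, so $(*)$ holds for $(M^{\mathbf r},Y^{\mathbf r})$. Put $\mathcal B=\phi(e\,\mathcal Ce)\phi^{-1}$. We have
$$e\,\mathcal Ce=\overline{\mathcal U(\mathcal W_{\mathbf r})\widehat\otimes\mathcal A_{\mathbf r}},\tag{6.2}$$
so $(\mathbb L,\mathcal B)$ is triangular and $\mathcal B$ is closed under limits.

By Lemma 6.4, $\mathbb M=e\mathbb M\oplus\mathbb M^+$. Let $\psi$ be the projection onto the first summand. We first show that $\psi\in\mathcal C$.

Choose $\chi_j\in\mathbb C[\xi]$ with $\chi_j\equiv1$ modulo $\xi^j$ and $\chi_j\equiv0$ modulo $\prod_t(\xi+b_t)^j$. For $g\in\mathbb C[x]$, we have $F_i^0[g]=\lim_jF_i[\chi_j(\hbar x)g]$, and similarly for $E_i^0$. So the coefficients of $E_i^0$, $F_i^0$ and $F_i^\infty$ lie in $\mathcal C$.

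Let $\mathcal G^+$ be the right ideal of the elements of $\mathcal C$ with image in $\mathbb M^+$. It contains each monomial in the coefficients of the $F_i^0$ and $F_i^\infty$ that involves some $F_i^\infty$. So $\mathcal G^+\mathbb M=\mathbb M^+$. Apply Lemma 5.3(2) to $e\,\mathcal C+\mathcal G^+$. In any bounded depth we obtain $1=ea+a^+$ with $a\in\mathcal C$ and $a^+\in\mathcal G^+$. Then $ea=\psi$ in that depth, and $\psi\in\mathcal C$ by completeness.

It follows that, if $a\in\mathcal C$ preserves $\mathbb M^+$, then the induced operator $\phi(\psi ae)\phi^{-1}$ on $\mathbb L$ lies in $\mathcal B$. This applies to the coefficients of $D_i$, $E_i^0$ and $F_i^0$. It also applies to
$$\lim_j\operatorname{Res}\,(1-\chi_j(\hbar u))(\hbar u)^s\,\partial_uD_i(u)\,D_i(u)^{-1},$$
which acts on $\mathbb L$ as $\hbar^s$ times the $s$-th power sum of the roots of $Q_i$. So $\mathcal B$ contains the coefficients of $Q_i$. Taking limits, it contains the coefficients of $\tilde D_i$, $\tilde E_i$ and $\tilde F_i$. Therefore $\overline{Y^{\mathbf r}}\subset\mathcal B$.

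We have $\overline{Y^{\mathbf r}}v=\mathbb L$. An element of $v^*\mathcal B$ is the restriction to $\mathbb L$ of a functional $\lambda\psi$ with $\lambda\in v^*\mathcal C$. By (6.1), $\lambda\psi\in Kv^*Y^+$. On each weight space of $\mathbb L$, the operator $E_i[g]$ is a $K$-linear combination of the coefficients of $\tilde E_i$. Hence $v^*\mathcal B=v^*\overline{Y^{\mathbf r}}$ by (5.1). Lemma 5.3(1) gives $\mathcal B=\overline{Y^{\mathbf r}}$. ∎

*Proof of Theorem 1.1.* Let $\mathcal F_{\mathbf r}$ be the Fock module of $\mathcal A_{\mathbf r}$. By Theorems 5.5 and 6.3, the pairs
$$(M_{\mathbf r}\otimes\mathcal F_{\mathbf r},\ \mathcal U(\mathcal W_{\mathbf r})\widehat\otimes\mathcal A_{\mathbf r})\qquad\text{and}\qquad(M^{\mathbf r},Y^{\mathbf r})$$
are triangular, and both actions are faithful. By Lemmas 6.4 and 6.5 and by (6.2), they satisfy the assumption of Lemma 5.4, so they are isomorphic. On both sides, $J_p$ is the annihilator of the part of depth less than $p$. Hence the isomorphism respects the topologies. ∎

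**Corollary 6.6.** *Let $X$ be a $\mathsf Q$-graded $Y_{\mathbf r}$-module whose heights are bounded above. Then $X\cong X'\otimes\mathcal F_{\mathbf r}$ for a $\mathcal W^k(\mathfrak{gl}(N),f)$-module $X'$ of the same kind, with the action given by Theorem 1.1, if and only if all $T_{ij}(u)$ act on $X$ as polynomials. The functor $X'\mapsto X'\otimes\mathcal F_{\mathbf r}$ is an equivalence onto the category of these modules.*

*Proof.* Such an $X$ is a module over the completion of $Y_{\mathbf r}$. It factors through $Y^{\mathbf r}$ exactly when $T(u)$ is polynomial. A graded $\mathcal A_{\mathbf r}$-module with heights bounded above is the tensor product of its vacuum space and $\mathcal F_{\mathbf r}$. The corollary now follows from Theorem 1.1. ∎

## Appendix A. The proof of Lemma 3.1

First let $l=1$. Since $\mathsf e\mapsto\mathsf e-z_1$ is an automorphism, we may assume $z_1=0$. Write $L=u+\mathsf e=L_-+L_0+L_+$, and put
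$$\Theta'=\sum_{c<h}\mathsf e_{hc}\mathsf e_{ch},\qquad\Theta_h=-\Theta'-\tfrac12\mathsf e_{hh}^2.$$
When $j-i=mn$, the right side of (3.1) acquires the extra term $m$ in each position $(c+mn,c)$. Using this, we find
$$[\Theta',L_{ij}]=(\mathsf pL_-L-LL_+\mathsf p)_{ij}-\sum_{c\equiv h}\sigma_cL_{cj}L_{ic}+\eta_{ij}.$$
Here $\sigma_c=\delta_{c\leq i}-\delta_{c\leq j}$. The term $\eta_{ij}$ is $m\,\mathsf e_{h+mn,h}$ if $i-j=mn$, and is zero if $i\not\equiv j$.

For $i\neq j$, we have $[L_{cj},L_{ic}]=\delta_{i\equiv j}L_{c+i-j,c}-L_{ij}$. Also $\sum_{c\equiv h}\sigma_c=\nu_i-\nu_j$. Hence
$$\sum_{c\equiv h}\sigma_cL_{cj}L_{ic}=\big((L_-+L_0)\mathsf pL-L\mathsf p(L_0+L_+)-[\nu,L]\big)_{ij}+\eta_{ij}.$$
The terms $\eta_{ij}$ cancel, and we obtain
$$-[\Theta',L]=(A_-+\mathsf pL_0-\nu)L-L(A_++\mathsf pL_0-\nu).$$
Now $\mathsf pL_0=\mathsf p(u-\alpha\nu+\mathsf e_{hh})$. By (3.1),
$$\mathsf e_{hh}\mathsf pL-L\mathsf p\,\mathsf e_{hh}-\tfrac12[\mathsf e_{hh}^2,L]=\tfrac12(\mathsf pL-L\mathsf p).$$
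This proves the case $l=1$.

For the induction step, write $T^\square=T'T''$. Let $\mathsf e'$ and $\mathsf e''$ be the sums of the $\mathsf e^{(a)}$ in the two factors. Put
$$\Omega=\sum_{1\le c\le n,\ d>c}(\mathsf p_{cc}-\mathsf p_{dd})\,\mathsf e'_{cd}\,\mathsf e''_{dc}.$$
Only pairs with $c\not\equiv d$ contribute, so (3.1) gives
$$[\Omega,T'T'']=A_-''T'T''-T'A_-''T''+T'A_+'T''-T'T''A_+'.$$
The two middle terms cancel the middle terms of $[\Theta_h'+\Theta_h'',T'T'']$, where $\Theta_h'$ and $\Theta_h''$ belong to the two factors. Thus $\Theta_h=\Theta_h'+\Theta_h''+\Omega$ has the required property. ∎

## Appendix B. The proof of Theorem 2.2

By $\tau$, we may work with $Y^+$. Let $\mathfrak n$ be the span of the $\mathsf e_{ij}$ with $i<j$. Then
$$\mathfrak n=\mathfrak n'\oplus\bigoplus_{m>0}\mathbb CI_m,$$
where $\mathfrak n'$ is the positive part of $\widehat{\mathfrak{sl}}(n)$ and $I_m=\sum_ae_{aa}t^m$ is central.

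Filter $Y^+$ by giving $E_i^{(s)}$ the *loop degree* $s-1$. The associated graded algebra is a quotient of $U(\tilde{\mathfrak n})$, where $\tilde{\mathfrak n}$ is defined by the leading terms of (2.4)–(2.6). By Enriquez [E, Proposition 1.6] (see [YZ, Section 2]), $\tilde{\mathfrak n}$ is a central extension of $\mathfrak n'[z]$. Its kernel has dimension one in each weight $[0,mn]$, $m>0$, and each positive loop degree, and is zero elsewhere. In loop degree zero, this is the Gabber–Kac theorem.

Theorem 3.2 gives homomorphisms $\rho_l$ on $Y^+$ whose values are polynomials in $z_1,\dots,z_l$. The maps
$$U(\mathfrak n[z])\to U(\mathfrak n)^{\otimes l}[z_1,\dots,z_l],\qquad xz^t\mapsto\sum_az_a^tx^{(a)},$$
are jointly injective. Let $\sigma\in U(\mathfrak n[z])$ be non-zero and homogeneous of degree $t$ in $z$. We say that $y\in Y^+$ has *order* $t$ and *symbol* $\sigma$ if, for every $l$, $\rho_l(y)$ equals the image of $\sigma$ modulo terms of lower degree in the $z_a$.

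Dividing $T^\square$ by $\prod_a(u-z_a)$ shows that
$$\rho_l(E_{ij}(u))=\sum_a\frac{\mathsf e^{(a)}_{ij}}{u-z_a}+(\text{terms of degree at most }-2\text{ in }u,z_1,\dots,z_l).$$
So $E_{ij}^{(s)}$ has the symbol $\mathsf e_{ij}z^{s-1}$.

We claim that every non-zero homogeneous element of $Y^+$ has a symbol. We argue by induction on the height.

For each element $xz^t$ of a homogeneous basis of $\mathfrak n'[z]$, choose a Lie polynomial in the $E_i^{(s)}$ of loop degree $t$ with this symbol.

Next fix $m>0$, $t\geq0$, and $i,j$ with $j+1-i=mn$. For $0\le c<n$, write $E^{(t+2)}_{i-c,j-c}=w_c+y_c$, where $w_c$ is a Lie polynomial of loop degree $t+1$ with the same symbol. By the induction hypothesis, $y_c$ is zero or has order at most $t$. Put
$$Z_{m,t}=\sum_c[w_c,E^{(1)}_{j-c}].$$
It has loop degree at most $t+1$. The coefficient of $u^{-t-2}$ in (2.7) shows that $Z_{m,t}$ has order $t$. Its symbol is $\alpha(t+1)\mathsf e_{i,j+1}z^t$ plus an element of the subalgebra generated by root spaces of height less than $mn$. Thus the symbol is
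$$\frac{\alpha(t+1)}{n}I_mz^t\quad\text{modulo}\quad U(\mathfrak n'[z])\otimes\mathbb C[I_{m'}z^{t'}\mid m'<m,\ t'\geq0].$$

Since $\alpha\neq0$, this triangular form shows that the ordered monomials in the chosen Lie polynomials and the $Z_{m,t}$ have linearly independent symbols. In the height under consideration, their number in each bounded loop degree equals the upper bound given by $U(\tilde{\mathfrak n})$. They therefore form a basis, which proves the claim.

It follows that the $\rho_l$ are jointly injective, so the root series are periodic. It also follows that the associated graded algebra of $Y^+$ for the order is $U(\mathfrak n[z])$. The symbols of the $E_{ij}^{(s)}$ with $1\le i\le n$ form a basis of $\mathfrak n[z]$. The PBW theorem for $\mathfrak n[z]$ completes the proof. ∎
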